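\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\jet}{\mathcal J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rept}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Random isometries with several typical angles]{Local limit theorems for random isometries of the plane with several typical rotation angles}
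\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y_N$ be the image of $0$ under a product of $N$ independent random isometries of the plane. We assume that their law is finitely supported and that its rotation angles are generated by $k\geq2$ angles $\theta_1,\dots,\theta_k$. For almost every choice of these angles and every symmetric law, we determine the finest scale at which $Y_N$ obeys a local central limit theorem. It is
\[
\exp\big(-\Theta(N^{k/(k+2)}(\log N)^{2/(k+2)})\big).
\]
When the rotation part has a drift, the local limit theorem holds down to the finer scale $\exp(-cN^{(k+1)/(k+3)}(\log N)^{2/(k+3)})$. For typical angles, the scale obtained by Drogin and Hern\'andez was $\exp(-c(\log N)^2)$. The proof is an induction on scales that combines a zero estimate, a non-divergence estimate for lattices of growing dimension, and the reverse Minkowski theorem.
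\end{abstract}
\maketitle

\section{Introduction}

This paper asks how small a ball can be before a random walk driven by planar isometries stops looking Gaussian on it. Let $\mu$ be a finitely supported probability measure on the orientation preserving isometries of $\R^2=\C$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put
\[
Y_N:=(g_1g_2\cdots g_N)(0).
\]
We always assume that $\supp\mu$ has no common fixed point and does not consist only of translations. There is then a unique point $x_*$ with $\E g_1(x_*)=x_*$, and $\sigma^2:=\frac12\E|g_1(x_*)-x_*|^2$ is positive. We say that $Y_N$ satisfies the \emph{local central limit theorem (LCLT) to scale $\delta_N$} if, for all large $N$, all $x_0\in\R^2$ and all $r\geq\delta_N$,
\begin{equation}\label{eq:LCLT}
\big|\Prob(Y_N\in B_r(x_0))-\Prob(x_*+\sigma\sqrt N Z\in B_r(x_0))\big|\leq CN^{-3/2}r^2 .
\end{equation}
Here $Z$ is a standard Gaussian vector in $\R^2$.

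Drogin and Hern\'andez~\cite{DH} proved an LCLT to scale $\exp(-c(\log N)^2)$ under a Diophantine condition on one rotation angle. If $\mu$ is symmetric and has an irrational rotation with rational cosine, they reached $\exp(-cN^{1/3}/(\log N)^2)$. They also showed that the exponent $1/3$ cannot be improved in a basic example with one angle. For two families of asymmetric measures, again with one angle and a rational cosine, they reached the exponent $1/2$.

A typical measure has as many independent angles as generators, and none of their cosines is algebraic. Only the first of these results applies to it. We find the correct scale for typical symmetric measures. Its exponent grows with the number of angles and tends to $1$.

Let $\T=\R/2\pi\Z$ and $\theta\in\T^k$. We say that $\mu$ \emph{has angles $\theta$} if every $g\in\supp\mu$ has the form
\[
g(x)=e^{i\ip{\kappa(g)}{\theta}}x+g(0),\qquad \kappa(g)\in\Z^k,
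\]
and the vectors $\kappa(g)$ span $\R^k$. Its \emph{drift} is $\beta:=\E\kappa(g_1)\in\R^k$. If $\theta_1,\dots,\theta_k,2\pi$ are rationally independent, then $\kappa(g)$ is determined by $g$, and symmetric measures have zero drift. Set
\[
\Phi_d(N):=N^{d/(d+2)}(\log N)^{2/(d+2)}.
\]

\begin{theorem}\label{thm:centered}
Let $k\geq2$. For almost every $\theta\in\T^k$, and every $\mu$ with angles $\theta$ and zero drift, there are $c,C>0$ such that the following hold.
\begin{enumerate}
\item $Y_N$ satisfies the LCLT to scale $\exp(-c\Phi_k(N))$.
\item For large $N$, the law of $Y_N$ has an atom of mass at least $\exp(-C\Phi_k(N))$. In particular \eqref{eq:LCLT} fails for $r=\exp(-C\Phi_k(N))$.
\end{enumerate}
\end{theorem}

The exceptional set of $\theta$ does not depend on the translation parts or on the weights. Some exceptional set is necessary. When all the $e^{i\theta_l}$ are algebraic there are atoms of mass at least $\exp(-CN^{1/3})$, whatever the value of $k$ (Proposition~\ref{prp:atoms}).

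Our second result shows that a drift takes the walk past the barrier of Theorem~\ref{thm:centered}(2).

\begin{theorem}\label{thm:drift}
Let $k\geq2$ and $\beta\in\R^k\setminus\{0\}$. For almost every $\theta\in\T^k$, and every $\mu$ with angles $\theta$ and drift $\beta$, there is $c>0$ such that $Y_N$ satisfies the LCLT to scale $\exp(-c\Phi_{k+1}(N))$.
\end{theorem}

For example, take almost any pair of isometries $g,g'$. For the uniform measure on $\{g^{\pm1},g'^{\pm1}\}$, the optimal scale is $\exp(-\Theta(\sqrt{N\log N}))$. For the uniform measure on $\{g,g'\}$, the LCLT holds to scale $\exp(-cN^{3/5}(\log N)^{2/5})$.

We do not claim that Theorem~\ref{thm:drift} is sharp. It is suggested in~\cite{DH} that asymmetric walks may satisfy the LCLT to scale $e^{-cN}$, and we do not prove this. Our argument also needs $k\geq2$.

\subsection{Commentary on the proof}\label{sec:overview}
We must bound the characteristic function of $Y_N$ at a frequency $\xi$ of very large modulus. The rotation part of $g_1\cdots g_N$ is a random walk on $\Z^k$. After rescaling $\xi$ by a constant, the characteristic function is bounded by the survival probability of this walk when it is killed at the site $s$ at a rate comparable to
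\[
\dist\big(\Rept(\xi e^{i\ip s\theta}),\Z\big)^2 .
\]
In time $w^2$ the walk explores a cube of side $w$ if $\beta=0$, and a $w^2\times w\times\dots\times w$ box if $\beta\ne0$. So we must show that the killing rate cannot be small on almost all of such a box.

Fix an orthonormal basis $f_1,\dots,f_k$ of $\R^k$ and $\nu\in\{1,2\}$. Put $d:=k-1+\nu$ and
\[
\Omega_w:=\{s\in\R^k:\ |\ip s{f_1}|\leq w^\nu,\ |\ip s{f_l}|\leq w\text{ for }l\geq2\},\qquad I_w:=\Omega_w\cap\Z^k .
\]
Thus $|I_w|\asymp w^d$. Both limit theorems come from the following statement.

\begin{theorem}\label{thm:nonres}
Let $k\geq2$. There is $\rho>0$ such that the following holds for almost every $\theta\in\T^k$. For every large $R$ there is $w\asymp(\log R/\log\log R)^{1/d}$ such that every $\xi\in\C$ with $|\xi|=R$ satisfies
\[
\#\big\{s\in I_w:\ \dist(\Rept(\xi e^{i\ip s\theta}),\Z)>1/w\big\}\geq\rho w^d .
\]
\end{theorem}

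Roughly speaking, call $\theta$ \emph{resonant} at scale $w$ if this fails. Call it \emph{flat} at scale $w$ if some nonzero trigonometric polynomial with small integer coefficients and frequencies in $I_w$ nearly vanishes to high order at $\theta$. The proof is an induction on $w$ with two steps.

\subsubsection{Resonances are rare among angles that are not flat}
A resonance is witnessed by the vector of nearest integers in $\Z^{I_w}$. This vector almost determines $\theta_1$, so it is enough to show that there are few witnesses as $\theta$ runs over a small cube. The witnesses are short vectors in a lattice of dimension $|I_w|$. By the reverse Minkowski theorem there are few of them, unless that lattice has a sublattice of unusually small covolume. A non-divergence estimate rules this out for most $\theta$ near any angle that is not flat.

\subsubsection{A flat angle is resonant at a smaller scale}
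If there are no resonances at smaller scales, we can find integer polynomials that behave like local coordinates at $\theta$. Products of $\ell$ of them give many polynomials that are distinguishable near $\theta$. A polynomial $P$ witnessing flatness would force all of these to be distinct modulo $P$. For large $\ell$ there are not enough residue classes, and this is where $k\geq2$ is used. The efficiency of this step is absorbed into the order of vanishing in the definition of flatness, which is a constant. So nothing is lost along the induction.

\subsection{Related works}
The closest work is~\cite{DH}. There the fine-scale problem is reduced to the values of integer polynomials at one point of the unit circle. The operators of Section~\ref{sec:low} go back to Kazhdan~\cite{Kaz} and Guivarc'h~\cite{Gui}. In dimension at least three, Varj\'u~\cite{Var} proved a local limit theorem to scale $\exp(-cN^{1/4})$ for dense rotation groups. Lindenstrauss and Varj\'u~\cite{LV} reached exponential scales under a spectral gap hypothesis, which never holds in the plane.

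The function $\Phi_k$ is familiar from return probabilities. It governs those of $\Z\wr\Z^k$, by Pittet and Saloff-Coste~\cite{PS}. It also governs those of the free metabelian group of rank $k$, by Erschler and by Saloff-Coste and Zheng (see~\cite{SZ}). Theorem~\ref{thm:centered}(2) is proved by the standard confinement argument behind their lower bounds. The new content is part (1), which says that for typical angles there is no other obstruction.

Bounding a set of bad parameters by counting sequences of nearest integers is the idea of Erd\H os~\cite{Erd} and Kahane~\cite{Kah} for Bernoulli convolutions. Their way of counting relies on $|\lambda|\ne1$, and we use the theorem of Regev and Stephens-Davidowitz~\cite{RS} in its place. Lemma~\ref{lem:nondiv} adapts the flag argument of Kleinbock and Margulis~\cite{KM}. Versions of that argument which control all sublattices appear in work of de Saxc\'e~\cite{Sax}. We need one whose constants do not depend on the dimension. Dimension counts of the kind used in Section~\ref{sec:flat} are standard in transcendence theory. Polynomials that vanish to high order at a typical point are also central in Amoroso's work on transcendence types~\cite{Amo}.

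\subsection{Notation}
We write $|\cdot|$ for the standard Euclidean norm, $\|\cdot\|_1$ for the $\ell^1$ norm, and $\ip xy=\Rept(x\bar y)$ for $x,y\in\C$. Constants $c,C>0$ may change from line to line. In Sections~\ref{sec:low} and~\ref{sec:reduction} they may depend on $\mu$.

For a finite set $I\subset\Z^k$ we identify $(p_s)\in\R^I$ with the trigonometric polynomial $P(\theta)=\sum_sp_se^{i\ip s\theta}$. The norms $|P|$ and $\|P\|_1$ refer to the coefficients. The \emph{$j$-jet} of $P$ at $\theta$ is
\[
\jet^j_\theta P:=\Big(\sum_sp_ss^\alpha e^{i\ip s\theta}\Big)_{|\alpha|\leq j}.
\]
Up to powers of $i$, it lists the derivatives of $P$ of order at most $j$. For a complex vector $\zeta=(\zeta_\alpha)_{|\alpha|\leq j}$ put
\[
y_s(\zeta,\theta):=\Rept\Big(\sum_\alpha\zeta_\alpha s^\alpha e^{i\ip s\theta}\Big).
\]
Then $\sum_sp_sy_s=\Rept\sum_\alpha\zeta_\alpha(\jet^j_\theta P)_\alpha$, so $\zeta\mapsto y(\zeta,\theta)$ is the transpose of $\jet^j_\theta$.

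A box in any orientation with sides $a_l\geq\sqrt k$ contains between $\prod(a_l-\sqrt k)$ and $\prod(a_l+\sqrt k)$ points of $\Z^k$. In particular $w^d\leq|I_w|\leq3^kw^d$ for $w\geq\sqrt k$.

\subsection{Structure of the paper}
Section~\ref{sec:low} treats bounded frequencies. Section~\ref{sec:reduction} deduces Theorems~\ref{thm:centered} and~\ref{thm:drift} from Theorem~\ref{thm:nonres}. Section~\ref{sec:lattices} contains two lemmas on lattices. Section~\ref{sec:flat} sets up the induction for Theorem~\ref{thm:nonres} and treats flat angles, and Section~\ref{sec:rare} shows that resonances are rare.

\section{Low frequency estimate}\label{sec:low}

In this section $\mu$ has angles $\theta$, and $\theta_1,\dots,\theta_k,2\pi$ are rationally independent. We move the origin to $x_*$. Then $\E g_1(0)=0$, and $Y_N=(g_1\cdots g_N)(x)$ for a fixed point $x$. Write $\theta(g)=\ip{\kappa(g)}\theta$ and
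\[
Tf(\xi):=\E\big[e^{i\ip\xi{g_1(0)}}f(e^{-i\theta(g_1)}\xi)\big].
\]
Then $\varphi_N(\xi):=\E e^{i\ip\xi{Y_N}}$ equals $T^N(e^{i\ip\cdot x})(\xi)$. The operator $T$ acts on the bounded functions on each circle $|\xi|=r$. We write $\|\cdot\|_r$ for the operator norm with respect to the supremum norm there, so that $\|T\|_r\leq1$.

Let $S_l$ be the random walk on $\Z^k$ with $S_0=0$ whose steps have the law of $\kappa(g_1)+\kappa(g_2)$.

\begin{lemma}\label{lem:FK}
There are $c,r_*>0$ such that for all $r>0$ and all integers $t\geq1$,
\[
\|T^{2t}\|_r\leq1-c\inf_{|\xi|=r_*r}\ \sum_{l=0}^{t-1}\E\min\Big\{\frac1t,\ \dist\big(\Rept(\xi e^{i\ip{S_l}\theta}),\Z\big)^2\Big\}.
\]
\end{lemma}

\begin{proof}
Some $g\in\supp\mu$ has exactly one fixed point, and some $g'\in\supp\mu$ does not fix it. Then $gg'$ and $g'g$ have the same rotation part, and their translation parts differ by some $v_0\neq0$. Let $\mathcal S$ be the event that $(g_1,g_2)$ is $(g,g')$ or $(g',g)$. Combining these two terms in the expectation defining $T^2$ gives
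\[
|T^2f(\xi)|\leq\E\big[(1-\mathbf 1_{\mathcal S}V(\xi))\,|f|(e^{-i\ip{S_1}\theta}\xi)\big],
\]
where
\[
V(\xi):=\min\big\{1/t,\ \dist(\ip\xi{v_0}/2\pi,\Z)^2\big\}\leq1-|\cos(\ip\xi{v_0}/2)|.
\]
Iterate this $t$ times. Let $\mathcal S_l$ be the copy of $\mathcal S$ attached to the step that leaves $S_l$; it is independent of $S_l$. The sum $\Sigma:=\sum_{l<t}\mathbf 1_{\mathcal S_l}V(e^{-i\ip{S_l}\theta}\xi)$ lies in $[0,1]$, so
\[
\|T^{2t}\|_r\leq\sup_{|\xi|=r}\E e^{-\Sigma}\leq1-\tfrac12\inf_{|\xi|=r}\E\Sigma .
\]
Since $\ip{e^{-i\ip s\theta}\xi}{v_0}=\Rept(\bar\xi v_0e^{i\ip s\theta})$, the lemma follows with $r_*=|v_0|/2\pi$.
\end{proof}

\begin{proposition}\label{prp:low}
For every $r_0$ there are $c,C>0$ such that for $|\xi|\leq r_0$,
\[
|\varphi_N(\xi)-e^{-\frac12\sigma^2N|\xi|^2}|\leq C(|\xi|+N|\xi|^3)e^{-cN|\xi|^2}.
\]
\end{proposition}

\begin{proof}
Let $s\ne0$ be a possible step of the walk and put $\alpha=\ip s\theta$, an irrational multiple of $\pi$. For each $l$ we have $S_l=ls$ with positive probability. One of $|\Rept\xi|$ and $|\Rept(\xi e^{i\alpha})|$ is at least $c|\xi|$. Also, for $\xi\neq0$ the numbers $\Rept(\xi e^{il\alpha})$, $l\geq0$, are dense in an interval, so they are not all integers. We use the first fact for small $\xi$, and the second together with compactness for the rest. This gives $t$ such that
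\[
\max_{l<t}\dist(\Rept(\xi e^{il\alpha}),\Z)\geq c|\xi|\qquad(|\xi|\leq r_*r_0).
\]
By Lemma~\ref{lem:FK},
\begin{equation}\label{eq:lownorm}
\|T^N\|_r\leq Ce^{-cNr^2}\qquad(r\leq r_0).
\end{equation}

Next we construct an approximate eigenfunction. Since $\E e^{-2i\theta(g_1)}\neq1$, there is $z_0\in\C$ with
\[
z_0(\E e^{-2i\theta(g_1)}-1)=\tfrac14\E\,\overline{g_1(0)}^{\,2}.
\]
Put $\psi(\xi)=1+\Rept(z_0\xi^2)$ and $\lambda=e^{-\sigma^2r^2/2}$, where $r=|\xi|\leq r_0$. We have $\E g_1(0)=0$ and $\ip\xi v^2=\frac12r^2|v|^2+\frac12\Rept(\xi^2\bar v^2)$. A Taylor expansion therefore gives $T\psi=\lambda\psi+O(r^3)$. Now write
\[
\varphi_N-\lambda^N=T^N(e^{i\ip\cdot x}-\psi)+\sum_{l<N}\lambda^{N-1-l}T^l(T\psi-\lambda\psi)+\lambda^N(\psi-1).
\]
Both $e^{i\ip\cdot x}-\psi$ and $\psi-1$ are $O(r)$, so \eqref{eq:lownorm} finishes the proof.
\end{proof}

\section{Reduction to the absence of resonances}\label{sec:reduction}

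Put $d=k$ if $\beta=0$, and $d=k+1$ otherwise.

\begin{proposition}\label{prp:high}
Fix $k\geq2$ and $\beta\in\R^k$. For almost every $\theta$, and every $\mu$ with angles $\theta$ and drift $\beta$, there are $c,C,r_0>0$ such that
\[
|\varphi_N(\xi)|\leq C\exp\Big(-cN\Big(\frac{\log\log|\xi|}{\log|\xi|}\Big)^{2/d}\Big)\qquad(|\xi|\geq r_0).
\]
\end{proposition}

\begin{proof}
The steps of $S_l$ generate a subgroup $M\Z^k$, where $M$ is a nonsingular integer matrix. Replace $S_l$ by $M^{-1}S_l$ and $\theta$ by $M^{\mathsf T}\theta$. The map $\theta\mapsto M^{\mathsf T}\theta$ preserves Haar measure, and there are only countably many $M$. So we may assume that the steps generate $\Z^k$, that their mean is $\beta'=2M^{-1}\beta$, and that $\theta$ satisfies the conclusion of Theorem~\ref{thm:nonres}. Here we take $\nu=1$ and the standard basis if $\beta=0$, and we take $\nu=2$ and $f_1=\beta'/|\beta'|$ otherwise.

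We claim that for large $w$ there are $s_0\in\Z^k$ and an integer $t\in[w^2,Cw^2]$ such that
\begin{equation}\label{eq:green}
\sum_{l<t}\Prob(S_l=s)\geq cw^{2-d}\qquad\text{for all }s\in s_0+I_w .
\end{equation}
Let $S_l'$ be the lazy walk, which stays put with probability $1/2$. Its clock spends an expected time $2$ at each value, so $\sum_{l<t}\Prob(S'_l=s)\leq2\sum_{l<t}\Prob(S_l=s)$. The differences of its possible steps generate $\Z^k$. The classical local limit theorem~\cite[Theorem 22.1]{BR} thus gives, for each fixed $A$,
\[
\Prob(S_l'=s)\geq c_Al^{-k/2}\qquad\text{if $l$ is large and }|s-l\beta'/2|\leq A\sqrt l .
\]
If $\beta=0$, take $s_0=0$ and sum over $w^2\leq l<2w^2$. Otherwise let $s_0$ be a lattice point nearest to $3w^2f_1$, and sum over the $l$ within distance $w$ of $2\ip s{f_1}/|\beta'|$. These $l$ are comparable to $w^2$, and the sum is at least $cw^{1-k}$. This proves \eqref{eq:green}.

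For large $r$, let $w$ be given by Theorem~\ref{thm:nonres} with $R=r_*r$. For $|\xi|=R$, apply that theorem to $\xi e^{i\ip{s_0}\theta}$. At least $\rho w^d$ sites $s\in s_0+I_w$ then satisfy $\dist(\Rept(\xi e^{i\ip s\theta}),\Z)^2\geq1/t$. Lemma~\ref{lem:FK} and \eqref{eq:green} give $\|T^{2t}\|_r\leq1-c$. Hence $\|T^N\|_r\leq Ce^{-cN/w^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:centered}(1) and Theorem~\ref{thm:drift}}
Let $L=\exp(c_1\Phi_d(N))$, and note that $N(\log N/\Phi_d(N))^{2/d}=\Phi_d(N)$. For large $N$ and $r_0\leq|\xi|\leq L$, Proposition~\ref{prp:high} gives
\[
|\varphi_N(\xi)|\leq C\exp(-cc_1^{-2/d}\Phi_d(N)).
\]
This is at most $CL^{-3}$ if $c_1$ is small. Integrating this bound and the bound of Proposition~\ref{prp:low}, we get
\begin{equation}\label{eq:L1}
\int_{|\xi|\leq L}|\varphi_N(\xi)-e^{-\frac12\sigma^2N|\xi|^2}|\,d\xi\leq CN^{-3/2}.
\end{equation}
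Lemma~\ref{lem:smoothing} turns this into the LCLT to scale $L^{-1/4}$.\qed

\subsection{Atoms}
The next proposition contains Theorem~\ref{thm:centered}(2).

\begin{proposition}\label{prp:atoms}
Let $\theta\in\T^k$ be arbitrary, and let $\mu$ have angles $\theta$ and zero drift. For large $N$, the law of $Y_N$ has an atom of mass at least $\exp(-C\Phi_k(N))$. If all the $e^{i\theta_l}$ are algebraic, it has one of mass at least $\exp(-CN^{1/3})$.
\end{proposition}

\begin{proof}
We use the original coordinates. Put $s_l=\kappa(g_1)+\dots+\kappa(g_l)$, so that $Y_N=\sum_{l=1}^Ne^{i\ip{s_{l-1}}\theta}g_l(0)$. Let $w\leq\sqrt N$ be a large integer. Suppose the walk $s_l$ starts in the ball of radius $w/2$. By the invariance principle, with probability at least $c$ it stays in the ball of radius $w$ for $w^2$ steps and ends in the ball of radius $w/2$. So $\max_{l\leq N}|s_l|\leq w$ with probability at least $\exp(-CN/w^2)$.

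On this event $Y_N=\sum_{g\in\supp\mu}P_g(\theta)g(0)$. Here the $P_g$ have integer coefficients, frequencies in $[-w,w]^k$, and $\|P_g\|_1\leq N$. There are at most $\exp(Cw^k\log N)$ such sums. Taking $w\asymp(N/\log N)^{1/(k+2)}$ gives the first claim.

In the algebraic case, choose a positive integer $q$ such that all the $qe^{\pm i\theta_l}$ are algebraic integers. Then $q^{kw}P_g(\theta)$ is an integer of a fixed number field, and its conjugates are bounded by $NC^w$. So $Y_N$ takes at most $(NC^w)^C$ values on the event. Take $w\asymp N^{1/3}$.
\end{proof}

\section{Two estimates for lattices of large dimension}\label{sec:lattices}

Given a Euclidean norm $\|\cdot\|$ on $\R^n$ and a rational subspace $U$, let $\covol(U)$ be the covolume of $U\cap\Z^n$ in $U$, with $\covol(0)=1$. For the standard norm we write $H(U)$ instead, and then $H(U)\geq1$. The function $\log\covol$ is \emph{submodular} (see~\cite{Gra}):
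\begin{equation}\label{eq:submod}
\covol(U+U')\covol(U\cap U')\leq\covol(U)\covol(U').
\end{equation}
The dual norm is denoted by $\|\cdot\|_*$. Suppose that $\|p\|^2=|p|^2+|Ap|^2$ for a linear map $A$, and let $\Pi_U$ be the standard orthogonal projection onto $U$. Then
\begin{align}
\covol(U)&=H(U)\det(\mathrm{Id}+A\Pi_UA^{\mathsf T})^{1/2},\label{eq:covol}\\
\|v\|_*^2&=\min\{|z|^2+|\zeta|^2:\ v=z+A^{\mathsf T}\zeta\}.\label{eq:dual}
\end{align}

\subsection{Non-divergence}
We use the Remez inequality of Brudnyi and Ganzburg~\cite{BG}. If $p\neq0$ is a real polynomial of degree at most $m$ and $K\subset\R^k$ is a cube, then
\begin{equation}\label{eq:remez}
\big|\{x\in K:|p(x)|\leq\lambda\sup\nolimits_K|p|\}\big|\leq C_k\lambda^{1/m}|K|\qquad(\lambda>0).
\end{equation}

\begin{lemma}\label{lem:nondiv}
Let $K_0\subset\R^k$ be a cube and let $E,\tau>0$. For $x\in K_0$, let $F_x$ be a submodular function on the rational subspaces of $\R^n$. Suppose that for every $U$:
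\begin{enumerate}
\item $F_x(U)$ is continuous in $x$, and $F_x(U)\geq\tau\codim U$;
\item there is a polynomial $p_U>0$ on $K_0$, of degree at most $m$, with $|2F_x(U)-\log p_U(x)|\leq1$;
\item $\sup_{x\in K_0}F_x(U)\geq E$.
\end{enumerate}
Then for every $D>0$,
\[
\big|\{x\in K_0:\inf\nolimits_UF_x(U)<E-D\}\big|\leq C\exp\Big(-\frac{D}{m(1+E/\tau)}\Big)|K_0|,
\]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Call $U$ \emph{low} on a cube $K$ if $\sup_{x\in K}F_x(U)<E$. To each half-open dyadic subcube $K$ of $K_0$ we attach a maximal chain $\mathcal C(K)$ of subspaces that are low on $K$. By (3), $\mathcal C(K_0)=\emptyset$. If $K$ has parent $K^+$, we choose $\mathcal C(K)$ to contain $\mathcal C(K^+)$, and we list its new elements in some order. By maximality, a new element is not low on $K^+$. By (1), these chains have at most $q:=\lfloor1+E/\tau\rfloor$ elements.

For $x\in K_0$, let $\mathcal C(x)$ be the union of the chains $\mathcal C(K)$ with $K\ni x$. Let $D_i(x)=E-F_x(U)>0$, where $U$ is the $i$th element to be added to $\mathcal C(x)$. Put $D_i(x)=0$ if there is no such element. For fixed $i$, the cubes $K$ at which the $i$th element is added are disjoint. On each of them we apply (2), and \eqref{eq:remez} on $K^+$. This gives $|\{D_i>t\}|\leq Ce^{-2t/m}|K_0|$ for $t>0$. Hence $e^{D_i/m}$ has mean at most $C$ on $K_0$. By convexity, so does $\exp(\sum_iD_i/(mq))$. By Markov's inequality it now suffices to prove that
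\begin{equation}\label{eq:chain}
F_x(U)\geq E-\sum_iD_i(x)\qquad\text{for every }U.
\end{equation}

Write $F=F_x$. Suppose that $W\notin\mathcal C(x)$ is comparable with every member of $\mathcal C(x)$. Then $W$ is not low on any dyadic cube containing $x$, so $F(W)\geq E$ by continuity. This proves \eqref{eq:chain} if $\mathcal C(x)$ is empty. Otherwise list $\mathcal C(x)$ as $U_1\subset\dots\subset U_l$, and put $U_{l+1}=\R^n$. Relabel the $D_i$ so that $F(U_i)=E-D_i$ for $i\leq l$, and put $D_{l+1}=0$.

We have $F(U\cap U_1)\geq E-D_1$. For $2\leq i\leq l+1$, the space $W_i=(U\cap U_i)+U_{i-1}$ lies between $U_{i-1}$ and $U_i$. So either $W_i=U_{i-1}$ or $F(W_i)\geq E-D_i$. Since $F(U_{i-1})<E$, submodularity gives
\[
F(U\cap U_i)-F(U\cap U_{i-1})\geq F(W_i)-F(U_{i-1})\geq-D_i .
\]
Summing over $i$ proves \eqref{eq:chain}.
\end{proof}

\subsection{Counting dual vectors}
For a lattice $\mathcal L$ put $\varrho_s(\mathcal L)=\sum_{v\in\mathcal L}e^{-\pi|v|^2/s^2}$, and let $\omega=10(\log n+2)$. The reverse Minkowski theorem~\cite[Theorem 1.2]{RS} states the following. If $\mathcal L$ has rank at most $n$ and all its sublattices have determinant at least $1$, then $\varrho_{1/\omega}(\mathcal L)\leq3/2$.

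We also use three consequences of Poisson summation~\cite[Section 2]{RS}. Here $\mathcal M$ is a primitive sublattice of $\mathcal L$.
\begin{gather*}
\varrho_s(\mathcal L-y)\leq\varrho_s(\mathcal L),\qquad\varrho_s(\mathcal L)\leq\varrho_s(\mathcal M)\varrho_s(\mathcal L/\mathcal M),\\
\varrho_s(\mathcal M)=\frac{s^{\operatorname{rank}\mathcal M}}{\det\mathcal M}\,\varrho_{1/s}(\mathcal M^*).
\end{gather*}

\begin{lemma}\label{lem:count}
Fix a Euclidean norm on $\R^n$ and put $F(U)=\log\covol(U)+\tau\codim U$. Suppose that $F(U)\geq F(\R^n)-\Delta$ for all rational $U$. Then every ball of radius $r$ for the dual norm contains at most $3\omega^n\exp(\Delta+\pi\omega^2e^{2\tau}r^2)$ points of $\Z^n$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be $\Z^n$ with the norm $e^\tau\|\cdot\|_*$. Its primitive sublattice $U^\perp\cap\Z^n$ has determinant $e^{F(U)-F(\R^n)}\geq e^{-\Delta}$. Let $\mathcal M$ be a sublattice of least determinant, possibly zero. It is primitive. By minimality, all sublattices of $\mathcal L/\mathcal M$ and of $\mathcal M^*$ have determinant at least $1$. Therefore
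\[
\varrho_{1/\omega}(\mathcal L-y)\leq\varrho_\omega(\mathcal M)\varrho_{1/\omega}(\mathcal L/\mathcal M)\leq\tfrac94\omega^ne^\Delta .
\]
Each point in the ball with centre $y$ contributes at least $\exp(-\pi\omega^2e^{2\tau}r^2)$ to the left side.
\end{proof}

\section{Resonant angles and flat angles}\label{sec:flat}

We now prove Theorem~\ref{thm:nonres}. We fix constants in the following order, all depending only on $k$ and $\nu$. First,
\[
\delta=2^{-d-5},\qquad j=3/\delta,\qquad b=2j+2,\qquad J=2\binom{j+k}{k}.
\]
Thus $J$ is the real dimension of the space of $j$-jets. Next,
\[
C_2=J(3j+5),\qquad\eps=\delta/(C_2+5).
\]
We choose $a>0$ so small that $8Jb^ka\leq\eps$ and $(3/a)^{1/d}\geq100k^2b$, and we put $\rho=\eps a$. Finally, $\ell\geq b$ is a large integer, chosen in the proof of Proposition~\ref{prp:flat}.

The parameter $\tau$ is an integer, large in terms of all these constants. A \emph{scale} is a power of two $w$ with $aw^d\geq3$ and $w\leq e^{5\tau}$. To a scale we attach
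\[
n=|I_w|,\qquad h=h(w)=aw^d\tau\geq3\tau,\qquad u=\frac{\eps h}{3\ell},\qquad\eta=e^{-u}.
\]
Every $s\in I_w$ has $|s|\leq kw^2\leq ke^{10\tau}$. As $\tau\to\infty$ we have $n\log\tau=o(h)$ and $\log w=o(h)$, uniformly over scales.

\begin{definition}
The angle $\theta$ is \emph{resonant} at scale $w$ if there is $\zeta=(\zeta_\alpha)_{|\alpha|\leq1}\in\C^{k+1}$ with $2^{-d}h\leq\log|\zeta|\leq h$ such that
\[
\dist(y_s(\zeta,\theta),\Z)\leq e^{-2\tau}
\]
for all but at most $\rho w^d$ sites $s\in I_w$. It is \emph{flat} at scale $w$ if there is a nonzero $P\in\Z^{I_w}$ with $|P|\leq ne^\tau$ such that
\[
|P(\theta+\eta x)|\leq\eta^{3\ell}=e^{-\eps h}\qquad\text{for all }x\in[-1,1]^k.
\]
\end{definition}

Both conditions define closed sets.

\begin{proposition}\label{prp:flat}
If $\theta$ is flat at scale $w$, then it is resonant at some scale smaller than $w$.
\end{proposition}

\begin{proposition}\label{prp:rare}
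For each scale $w$, the set of $\theta$ that are resonant but not flat at scale $w$ has measure at most $Ce^{-c\tau}$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:nonres}}
Suppose that $\theta$ is resonant at some scale. By Proposition~\ref{prp:flat}, it is not flat at the least such scale. There are $O(\tau)$ scales, so by Proposition~\ref{prp:rare} these $\theta$ have measure at most $C\tau e^{-c\tau}$. By the Borel--Cantelli lemma, for almost every $\theta$ and all large $\tau$, the angle $\theta$ is resonant at no scale.

Given a large $R$, put $\tau=\lfloor(\log\log R)/4d\rfloor$. Let $w$ be the least power of two with $aw^d\tau\geq\log R$. Then $w^d\asymp\log R/\log\log R$ and $e^{2\tau}\leq w\leq e^{5\tau}$. So $w$ is a scale, and $2^{-d}h\leq\log R\leq h$. Apply the absence of resonance to $\zeta=(\xi,0,\dots,0)$.\qed

\subsection{Prescribing values and gradients}
We use Banaszczyk's transference theorem~\cite{Ban}. If all nonzero vectors of the dual of a lattice of rank $n$ have length at least $\lambda$, then the covering radius of the lattice is at most $n/\lambda$.

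\begin{lemma}\label{lem:prescribe}
There is $C_0\geq3\cdot2^d+14$, depending only on $k$, with the following property. Suppose that $\theta$ is not resonant at any scale up to and including $w$. Then for every $\chi\in\C^{k+1}$ with $|\chi|\leq1$ there is $Q\in\Z^{I_w}$ with
\[
\|Q\|_1\leq e^{C_0\tau},\qquad|\jet^1_\theta Q-\chi|\leq e^{C_0\tau-h(w)}.
\]
\end{lemma}

\begin{proof}
Let $h_*<3\cdot2^d\tau$ be the value of $h$ at the least scale, and put $C_1=3\cdot2^d+14$. The ranges of $\log|\zeta|$ at the scales up to $w$ cover $[2^{-d}h_*,h]$. So no $\zeta$ with $\log|\zeta|$ in this interval satisfies
\begin{equation}\label{eq:allclose}
\dist(y_s(\zeta,\theta),\Z)\leq e^{-2\tau}\quad\text{for all }s\in I_w.
\end{equation}
Taking $|\zeta|=e^{h_*}$ and using homogeneity, we get $|y(\zeta,\theta)|\geq e^{-C_1\tau}|\zeta|$ for all $\zeta$. Hence there is $p\in\R^{I_w}$ with $\jet^1_\theta p=\chi$ and $|p|\leq e^{C_1\tau}$.

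Give $\R^{I_w}$ the norm $\|P\|^2=|P|^2+e^{2h}|\jet^1_\theta P|^2$. We claim that every nonzero integer vector $v$ has $\|v\|_*\geq e^{-C_1\tau}$. If not, then by \eqref{eq:dual} we can write $v=z+y(\zeta,\theta)$ with $|z|<e^{-C_1\tau}$ and $|\zeta|<e^h$. Some $|y_s|$ is at least $1/2$, so $|\zeta|\geq e^{-12\tau}$. Put $q=\lceil e^{h_*}/(2|\zeta|)\rceil$. Then $q\leq e^{(C_1-2)\tau}$ and $e^{h_*}/2\leq|q\zeta|\leq e^h$. So $q\zeta$ satisfies \eqref{eq:allclose}, which is a contradiction.

By transference there is an integer $Q$ with $\|Q-p\|\leq ne^{C_1\tau}$. Since $n\leq3^ke^{5d\tau}$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:flat}}
Let $P$ witness flatness at scale $w$. Note that $|P|\leq e^{C_0\tau}$. Since $k\geq2$, we have $\nu/d\leq2/3$. In this proof, constants without subscripts do not depend on $\ell$.

\emph{Bounded scales.} Suppose first that $u\leq4C_0\tau$. Then $w^d\leq C\ell$, so $w^\nu\leq C\ell^{2/3}$. For large $\ell$, it follows that $P$ is a monomial times a polynomial in $e^{i\theta_1},\dots,e^{i\theta_k}$ whose partial degrees sum to at most $2\ell$. Some coefficient of $P$ is at least $1$ in modulus. Lagrange interpolation in each variable gives $\max_x|P(\theta+\eta x)|\geq c_\ell\eta^{2\ell}$. This exceeds $\eta^{3\ell}$, because $\eta\leq e^{-\eps\tau/\ell}$. So this case does not occur.

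From now on $u>4C_0\tau$. Let $w'$ be the least scale with $h(w')\geq3u$. It is not the least of all scales, so
\begin{equation}\label{eq:wprime}
3u\leq h(w')<3\cdot2^du,\qquad\text{and hence}\qquad(\eps/\ell)^{1/d}w\leq w'<w .
\end{equation}
Suppose, for a contradiction, that $\theta$ is not resonant at any scale up to and including $w'$.

\emph{Many distinguishable polynomials.} Let $\Gamma=\eta^{1/4}\Z\cap[0,1]$. Apply Lemma~\ref{lem:prescribe} at scale $w'$, together with Taylor's formula. The second derivatives of the resulting polynomials are $O(e^{(C_0+20)\tau})$, and $u>4C_0\tau$. So we obtain $Q_0,\dots,Q_k$ and $A_\gamma$ $(\gamma\in\Gamma)$ in $\Z^{I_{w'}}$, of $\ell^1$ norm at most $e^{C_0\tau}$, such that for $x\in[-1,1]^k$,
\begin{gather*}
Q_0(\theta+\eta x)=\eta+O(\eta^{3/2}),\qquad Q_l(\theta+\eta x)=\eta x_l+O(\eta^{3/2})\quad(1\leq l\leq k),\\
A_\gamma(\theta+\eta x)=\gamma+O(\eta^{3/2}).
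\end{gather*}
Let $\mathcal A$ be the set of $\alpha=(\alpha_0,\dots,\alpha_k)\in\Z_{\geq0}^{k+1}$ with $|\alpha|<\ell$. For $\boldsymbol\gamma\in\Gamma^{\mathcal A}$ put
\[
W_{\boldsymbol\gamma}=\sum_{\alpha\in\mathcal A}A_{\gamma_\alpha}Q_0^{\alpha_0}\cdots Q_k^{\alpha_k}.
\]
These polynomials have frequencies in $I:=\ell\Omega_{w'}\cap\Z^k$, and $\ell^1$ norm at most $R_0:=e^{2\ell C_0\tau}$. We have $|\mathcal A|\geq c\ell^{k+1}$ and $|I|\leq C\ell^kw'^d$. So \eqref{eq:wprime} gives
\begin{equation}\label{eq:many}
\log|\Gamma^{\mathcal A}|\geq\tfrac14|\mathcal A|u\geq c\,\ell\,|I|\,\tau .
\end{equation}

Let $\boldsymbol\gamma\neq\boldsymbol\gamma'$, and let $q<\ell$ be the least value of $|\alpha|$ at which they differ. Then
\[
(W_{\boldsymbol\gamma}-W_{\boldsymbol\gamma'})(\theta+\eta x)=\eta^q\Big(\sum_{|\alpha|=q}(\gamma_\alpha-\gamma'_\alpha)x_1^{\alpha_1}\cdots x_k^{\alpha_k}+O_\ell(\eta^{1/2})\Big).
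\]
The monomials in the sum are distinct, and one coefficient is at least $\eta^{1/4}$ in modulus. Therefore
\begin{equation}\label{eq:separated}
\max_{x\in[-1,1]^k}|(W_{\boldsymbol\gamma}-W_{\boldsymbol\gamma'})(\theta+\eta x)|\geq c_\ell\eta^{q+1/4}\geq\eta^\ell .
\end{equation}

\emph{They are distinct modulo $P$.} Let $U=P\cdot\R^I$. Suppose that $W_{\boldsymbol\gamma}-W_{\boldsymbol\gamma'}=PG$ with $G\in\R^I$. We use the Mahler measure $\mathsf M$, which is multiplicative and is at least $1$ on nonzero integer polynomials. It satisfies $\mathsf M(G)\leq\|G\|_1\leq2^{D}\mathsf M(G)$, where $D$ is the sum of the partial degrees of $G$~\cite{Mah}. Here $D\leq C\ell w'^\nu=o(u)$. So
\[
\|G\|_1\leq2^D\mathsf M(PG)\leq2^{D+1}R_0\leq\eta^{-\ell}.
\]
By flatness, $|(PG)(\theta+\eta x)|\leq\eta^{2\ell}$ on $[-1,1]^k$. This contradicts \eqref{eq:separated}. Thus the $W_{\boldsymbol\gamma}$ are distinct modulo $U$.

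\emph{There are too few classes.} Put $\lambda=(w/w')^\nu/\ell$. By \eqref{eq:wprime} we have $1/\ell\leq\lambda\leq C\ell^{-1/3}$, and we may assume $\lambda\leq1$. Since $\Omega_w\subset\lambda\ell\Omega_{w'}$, both $U$ and the $W_{\boldsymbol\gamma}$ lie in $\R^{I'}$, where $I'=(1+\lambda)\ell\Omega_{w'}\cap\Z^k$. The codimension of $U$ there is
\[
|I'|-|I|\leq C\lambda|I|\leq C\ell^{-1/3}|I| .
\]
The orthogonal projection of $\Z^{I'}$ to $U^\perp$ is a lattice of determinant $1/H(U)$, and $H(U)\leq|P|^{|I|}$ by Hadamard's inequality. Its covering radius is at most $\sqrt{|I'|}\leq R_0$. Comparing volumes of Voronoi cells, we see that it has at most $|P|^{|I|}(4R_0)^{|I'|-|I|}$ points of norm at most $R_0$. The projections of the $W_{\boldsymbol\gamma}$ are distinct points of this kind. So
\[
\log|\Gamma^{\mathcal A}|\leq C(1+\ell^{2/3})\,|I|\,\tau .
\]
For large $\ell$ this contradicts \eqref{eq:many}. We fix such an $\ell$.\qed

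\section{Resonances are rare}\label{sec:rare}

In this section we prove Proposition~\ref{prp:rare}. Fix a scale $w$, and write $\jet_\theta=\jet^j_\theta$.

Tile $\T^k$ by equal cubes of side between $\eta/2$ and $\eta$. The set where $|\sin\theta_1|<2\eta$ has measure $O(\eta)=O(e^{-c\tau})$. So we need only consider tiles containing a point $\theta^0$ that is not flat and has $|\sin\theta^0_1|\geq2\eta$. Such a tile lies in $K_0=\theta^0+[-\eta,\eta]^k$, and $|\sin\theta_1|\geq\eta$ on $K_0$. It suffices to show that the resonant angles make up a proportion at most $Ce^{-c\tau}$ of $K_0$.

For $\theta\in K_0$, define a norm on $\R^{I_w}$ and a function on its rational subspaces by
\[
\|P\|_\theta^2=|P|^2+e^{4h}|\jet_\theta P|^2,\qquad F_\theta(U)=\log\covol_\theta(U)+\tau\codim U .
\]
Since $\jet_\theta$ has operator norm $e^{o(h)}$, formula \eqref{eq:covol} gives
\begin{equation}\label{eq:full}
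F_\theta(\R^{I_w})\leq(2J+o(1))h .
\end{equation}

\subsection{Most of the lattices have no small subspace}
Let $I^0=\{0,\dots,b-1\}^k$. By the choice of $a$, both $I^0+\{-2,\dots,2\}^k$ and $I^0+(\frac12\Omega_w\cap\Z^k)$ are contained in $I_w$.

\begin{lemma}\label{lem:inverse}
For $\theta\in K_0$, the restriction of $\jet_\theta$ to $\R^{I^0}$ is onto. It has a right inverse of norm at most $Ce^{\eps h}$.
\end{lemma}

\begin{proof}
View elements of $\R^{I^0}$ as polynomials in $X_1,\dots,X_k$, evaluated near $z=(e^{i\theta_1},\dots,e^{i\theta_k})$. A $j$-jet determines the Taylor polynomial of degree $j$ at $z$, and conversely, through bounded linear maps. Given a jet of norm $1$, let $G_1$ be a complex polynomial of degree at most $j$ such that $G_2=(X_1-\bar z_1)^{j+1}G_1$ has this jet at $z$. Since $|z_1-\bar z_1|\geq2\eta$, we have $|G_2|\leq C\eta^{-b}\leq Ce^{\eps h}$. The polynomial $\overline{G_2}$ with conjugate coefficients is divisible by $(X_1-z_1)^{j+1}$, so its jet at $z$ is zero. Take $G_2+\overline{G_2}$.
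\end{proof}

\begin{lemma}\label{lem:start}
Every rational subspace $U$ satisfies $\sup_{\theta\in K_0}F_\theta(U)\geq(2J-C_2\eps)h$.
\end{lemma}

\begin{proof}
We may assume that $\log H(U)+\tau\codim U<2Jh$. Then $H(U)\leq e^{2Jh}$ and $\codim U\leq2Jaw^d$. Let $I^-=\frac12\Omega_w\cap\Z^k$, which has at least $w^d/2$ points. Define
\[
U'=\{P\in\R^{I^-}:\ P\cdot\R^{I^0}\subset U\}.
\]
This is an intersection of $b^k$ subspaces of $\R^{I^-}$. Each is a shifted copy of the intersection of $U$ with a coordinate subspace. So by \eqref{eq:submod},
\[
H(U')\leq e^{2Jb^kh},\qquad\dim U'\geq w^d/2-2Jb^kaw^d\geq w^d/4 .
\]
By Minkowski's theorem, $U'$ contains a nonzero integer vector $P$ with
\[
|P|\leq\sqrt n\exp(8Jb^kh/w^d)\leq\sqrt n\min\{e^\tau,e^{\eps h}\}.
\]
Here we used $h/w^d=a\tau\leq ah$. Since $\theta^0$ is not flat, there is $\theta\in K_0$ with $|P(\theta)|>e^{-\eps h}$.

Both $\|P\|_1$ and $|\jet_\theta P|$ are at most $e^{2\eps h}$. By the Leibniz rule, $\jet_\theta(PG)$ is obtained from $\jet_\theta G$ by multiplication by a truncated power series with constant term $P(\theta)$. Summing a geometric series, we see that the inverse of this operation has norm at most $Ce^{(3j+1)\eps h}$. Combine this with Lemma~\ref{lem:inverse} and the inclusion $P\cdot\R^{I^0}\subset U$. We find that $\jet_\theta|_U$ has a right inverse of norm at most $e^{(3j+5)\eps h}$. So it has $J$ singular values of size at least $e^{-(3j+5)\eps h}$. Now apply \eqref{eq:covol}.
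\end{proof}

We check the other hypotheses of Lemma~\ref{lem:nondiv}. Submodularity is \eqref{eq:submod}, and (1) is clear. For (2), note that
\[
\theta\mapsto\det(\mathrm{Id}+e^{4h}\jet_\theta\Pi_U\jet_\theta^{\mathsf T})
\]
is a trigonometric polynomial with frequencies of size $O(w^2)$ and values in $[1,e^{5Jh}]$. Let $m=\lceil36J\ell/\eps\rceil$. By Bernstein's inequality, on $K_0$ this function differs from its Taylor polynomial of degree $m$ at $\theta^0$ by at most
\[
(Cw^2\eta)^{m+1}e^{5Jh}\leq\eta^{m/2}e^{5Jh}\leq1/2 .
\]
Together with \eqref{eq:covol}, this gives (2).

We apply Lemma~\ref{lem:nondiv} with $E=(2J-C_2\eps)h$ and $D=\eps h$, noting that $1+E/\tau\leq3Jh/\tau$. Call $\theta\in K_0$ \emph{good} if
\begin{equation}\label{eq:good}
F_\theta(U)\geq F_\theta(\R^{I_w})-(C_2+2)\eps h\qquad\text{for all rational }U.
\end{equation}
By \eqref{eq:full}, all but a proportion $Ce^{-c\tau}$ of $K_0$ is good.

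\subsection{Proof of Proposition~\ref{prp:rare}}
Divide $K_0$ into equal cubes of side between $\frac12e^{-\delta h}$ and $e^{-\delta h}$. The cubes that contain no good point have total measure at most $Ce^{-c\tau}|K_0|$. Let $K$ be one of the other cubes, and let $\theta^*\in K$ be good. It suffices to show that the resonant angles make up a proportion at most $Ce^{-2\delta h}$ of $K$.

For each resonant $\theta\in K$ choose $\zeta$ as in the definition. Put $y=y(\zeta,\theta)$, and let $v\in\Z^{I_w}$ be an integer vector nearest to $y$. We call $v$ the \emph{witness} of $\theta$.

\emph{There are few witnesses.} Let $\|\cdot\|_*$ be dual to $\|\cdot\|_{\theta^*}$. In the formula for $y_s$, replace $e^{i\ip s{\theta-\theta^*}}$ by its Taylor polynomial of degree $j-1$. Since $j\delta=3$ and $|\zeta|\leq e^h$, this gives
\[
|y_s-y_s(\zeta^*,\theta^*)|\leq e^{-2h+o(h)}\qquad(s\in I_w)
\]
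for some $\zeta^*=(\zeta^*_\alpha)_{|\alpha|\leq j}$ with $|\zeta^*|\leq Ce^h$. By \eqref{eq:dual} and $h\geq3\tau$, we get $\|y\|_*\leq\sqrt n\,e^{-2\tau}$.

By resonance, $v-y$ is within Euclidean distance $\sqrt n\,e^{-2\tau}$ of a vector $z$ that has entries in $e^{-2\tau}\Z\cap[-\frac12,\frac12]$, at most $\rho w^d$ of them nonzero. The number of such $z$ is at most $4^ne^{2\rho w^d\tau}=e^{(2\eps+o(1))h}$. Moreover $\|v-z\|_*\leq2\sqrt n\,e^{-2\tau}$.

Apply Lemma~\ref{lem:count} to each of these balls, using \eqref{eq:good}. Since $\omega=O(\tau)$, the factors $\omega^n$ and $\exp(4\pi\omega^2ne^{-2\tau})$ are $e^{o(h)}$. So the number of witnesses is at most
\[
e^{(C_2+4+o(1))\eps h}\leq e^{\delta h}.
\]

\emph{A witness almost determines $\theta_1$.} By Lemma~\ref{lem:inverse} there is $G\in\R^{I^0}$ with $\jet^1_\theta G=\bar\zeta/|\zeta|$ and $|G|\leq Ce^{\eps h}$. Pairing $G$ with $y$ gives $|\zeta|\geq e^{32\delta h}$. Hence, if $s\in I^0$ maximizes $|v_s|$, then $|v_s|\geq e^{16\delta h}$. This site can be chosen to depend only on $v$.

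Let $\mathsf S$ be the shift in the first coordinate, and put $\lambda=2\cos\theta_1$. The sequence $y$ is annihilated by $(\mathsf S-\lambda+\mathsf S^{-1})^2$, and all entries of $v-y$ are at most $1/2$ in modulus. So
\[
\big|((\mathsf S-\lambda+\mathsf S^{-1})^2v)_s\big|\leq8 .
\]
The expression on the left is a quadratic polynomial in $\lambda$. It is determined by $v$, and its leading coefficient is $v_s$. Thus $\lambda$ is within $3e^{-8\delta h}$ of one of its two roots. This confines $\theta_1$ to a set of measure at most $Ce^{-4\delta h}$ that depends only on $v$.

Each witness therefore accounts for a proportion at most $Ce^{-3\delta h}$ of $K$. All the witnesses together account for at most $Ce^{-2\delta h}$. This proves Proposition~\ref{prp:rare}, and with it Theorems~\ref{thm:nonres}, \ref{thm:centered} and~\ref{thm:drift}.\qed

\appendix
\section{From the Fourier bound to small balls}

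We include the usual smoothing argument for completeness. The origin is at $x_*$, as in Section~\ref{sec:low}.

\begin{lemma}\label{lem:smoothing}
If \eqref{eq:L1} holds with $L\geq N^{20}$ and $N\geq2$, then \eqref{eq:LCLT} holds for all $r\geq L^{-1/4}$.
\end{lemma}

\begin{proof}
Put $r'=r/N$. Let $\psi$ be a fixed smooth probability density supported in the unit ball. Let $f^\pm$ be the convolution of $r'^{-2}\psi(\cdot/r')$ with the indicator of $B_{r\pm r'}(x_0)$. Then $f^-\leq\mathbf 1_{B_r(x_0)}\leq f^+$, and
\[
\int(f^+-f^-)\leq Cr^2/N,\qquad|\widehat{f^\pm}(\xi)|\leq Cr^2\min\{1,(r'|\xi|)^{-3}\}.
\]
By Fourier inversion and \eqref{eq:L1},
\[
|\E f^\pm(Y_N)-\E f^\pm(\sigma\sqrt NZ)|\leq Cr^2(N^{-3/2}+r'^{-3}L^{-1})\leq Cr^2N^{-3/2}.
\]
The density of $\sigma\sqrt NZ$ is at most $C/N$. So $\E(f^+-f^-)(\sigma\sqrt NZ)\leq Cr^2N^{-2}$, and \eqref{eq:LCLT} follows.
\end{proof}

\end{document}
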